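\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Pinched Einstein metrics on doubles of hyperbolic manifolds with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Hamenst\"adt and J\"ackel that in each dimension $n\geq 4$, infinitely many closed manifolds carry a negatively curved Einstein metric without being homeomorphic to a locally symmetric space. The Einstein metrics we obtain have sectional curvature arbitrarily close to $-1$.
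\end{abstract}

\maketitle

\section{Introduction}

In dimension $n\geq 4$, no amount of negative pinching forces a closed manifold to be hyperbolic. This was discovered by Gromov and Thurston \cite{GT87}, whose examples are branched covers of arithmetic hyperbolic manifolds. Fine and Premoselli \cite{FP20} found negatively curved Einstein metrics on four-dimensional manifolds of this kind. Hamenst\"adt and J\"ackel \cite{HJ24} then treated all dimensions; see \cite{H26} for a recent account.

The purpose of this article is to give a simpler proof of their main theorem, which is the following statement without its last sentence.

\begin{theorem}\label{main}
Let $n\geq 4$ and $\epsilon>0$. There are infinitely many smooth closed $n$-manifolds $X$, no two of them homeomorphic, such that
\begin{enumerate}
\item $X$ carries a metric whose sectional curvature lies in $[-1-\epsilon,-1+\epsilon]$;
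\item $X$ carries an Einstein metric of negative sectional curvature;
\item no closed locally symmetric space is homeomorphic to $X$.
\end{enumerate}
Moreover, a single metric satisfies both (1) and (2), and ``homeomorphic'' can be replaced by ``homotopy equivalent'' throughout.
\end{theorem}

In \cite{HJ24}, properties (1) and (2) are realized by different metrics, because near the branch locus the Einstein metric is close to a fixed model of non-constant curvature. Our manifolds are constructed as doubles rather than as cyclic branched covers. In particular, we do not reprove the results of \cite{HJ24} which are specific to branched covers.

\subsection{Sketch of proof}

A branched cover has cone angle at least $4\pi$. To remove such a singularity, the articles \cite{FP20,HJ24} glue an explicit Einstein metric into a very wide tube. In \cite{HJ24} the tube is produced by subgroup separability, and a virtual retraction from \cite{BHW11} makes its core null-homologous. We avoid all of this by making the cone angle close to $2\pi$ from the start.

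Namely, we find closed hyperbolic manifolds $M_N$ with two totally geodesic hypersurfaces $H_1,H_2$ which meet at a constant angle $\alpha_N$, such that
\begin{equation}\label{eq: key}
 \alpha_N\neq\frac{\pi}{2},\qquad \alpha_N\to\frac{\pi}{2},\qquad \sup_N\,\vol(H_1\cap H_2)<\infty.
\end{equation}
The hypersurfaces come from the normal vectors $e_1$ and $e_1+Ne_2$. The volume stays bounded essentially because the plane spanned by these vectors does not depend on $N$, and the proof uses only congruences in $\bbZ[\sqrt2]$.

Cut $M_N$ along $H_1\cup H_2$, and double a component first along one face and then along the other. The cone angles of the resulting manifold $X$ are $4\alpha_N$ or $4\pi-4\alpha_N$. A cutoff function in a tube of radius one makes the metric smooth. By \eqref{eq: key}, its curvature tends to $-1$ both uniformly and in $L^2$, and the contraction principle yields an Einstein metric nearby.

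Finally, if all these doubles were locally symmetric, then by Mostow rigidity the components could be made right-angled without changing their faces. Gluing them back together would give a hyperbolic manifold homotopy equivalent to $M_N$ in which $H_1$ and $H_2$ are orthogonal. Mostow rigidity forbids this.

The new ingredient is \eqref{eq: key}, together with its use for all three properties at once. The other ideas have the following sources. Reflecting hyperbolic sectors and smoothing the cone angle is due to Gromov and Thurston. Cutting along two rational hypersurfaces and doubling is Agol's inbreeding construction \cite{Ag06}, in which the hypersurfaces are disjoint. Our congruence argument begins with a variant of the Margulis--Vinberg lemma of Belolipetsky and Thomson \cite[Lemma 3.1]{BT11}; for earlier work on intersections in congruence covers, see \cite[Section 5]{Mil03}. The perturbation result is known: it belongs to a line of work begun by Tian, see \cite{HJ22} and \cite[Corollary 1.3]{J25}. We prove it in full, following \cite[Section 4]{HJ24} but without the De Giorgi--Nash--Moser estimate. The idea of contradicting Mostow rigidity by regluing sectors is taken from \cite[Section 5]{HJ24}, where it is traced to \cite[Remark 3.6]{GT87}. We replace the analysis of fixed point sets given there by a standard equivariant homotopy equivalence.

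\subsection{Structure of the article}
Section \ref{sec: prelim} collects the classical tools. In Section \ref{sec: hypersurfaces} we establish \eqref{eq: key} and define the doubles. Section \ref{sec: Einstein} equips them with Einstein metrics. In Section \ref{sec: not symmetric} we exclude locally symmetric spaces and finish the proof of Theorem \ref{main}.

\section{Preliminaries}\label{sec: prelim}

\subsection{The Einstein operator}

Let $(X,g)$ be a closed Riemannian $n$-manifold. For a symmetric $(0,2)$-tensor $h$ put $\beta_g h=\delta_g h+\frac12 d\tr_g h$, where $\delta_g$ is the negative of the divergence. For a one-form $\omega$ let $\delta_g^*\omega$ be the symmetric part of $\nabla\omega$. The \emph{Einstein operator} in Bianchi gauge \cite{Biq00,And06} is defined for $|h|\leq\frac12$ by
\[
 \Phi(h)=\Ric(g+h)+(n-1)(g+h)+\delta^*_{g+h}\beta_g h.
\]
By the variation formula for the Ricci tensor \cite[Theorem 1.174]{Bes87}, its linearization at $0$ is
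\[
 \cL=\tfrac12\Delta_L+(n-1),
\]
where $\Delta_L$ is the Lichnerowicz Laplacian. Write $*$ for a universal bilinear contraction. The Levi-Civita connections of $g+h$ and $g$ differ by a tensor of the form $(g+h)^{-1}*\nabla h$. Hence
\begin{equation}\label{eq: expansion}
 \Phi(h)=\Phi(0)+\cL h+Q(h),\qquad Q(h)=A_1(h)*\nabla^2h+A_2(h)*\nabla h*\nabla h,
\end{equation}
where $A_1,A_2$ are smooth functions of the value of $h$, depending only on $n$, and $A_1(0)=0$. The next fact is standard, see \cite[Lemma 2.1]{And06}.

\begin{lem}[Zeros of $\Phi$]\label{lem: zeros}
Let $h\in C^{2,1/2}$ be sufficiently $C^0$-small, depending only on $n$. If $\Phi(h)=0$ and $\hat g=g+h$ has negative Ricci curvature, then $\hat g$ is smooth and $\Ric(\hat g)=-(n-1)\hat g$.
\end{lem}

\begin{proof}
By \eqref{eq: expansion}, the equation $\Phi(h)=0$ is a strongly elliptic quasilinear system, so $h$ is smooth. Put $\omega=\beta_gh$. The operator $\beta_{\hat g}$ annihilates $\hat g$ and, by the Bianchi identity, also $\Ric(\hat g)$. Therefore, with respect to $\hat g$,
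\[
 0=2\beta_{\hat g}\delta^*_{\hat g}\omega=\nabla^*\nabla\omega-\Ric(\omega).
\]
Integration against $\omega$ gives $\omega=0$.
\end{proof}

\subsection{The Schauder estimate}

A sequence of closed Riemannian $n$-manifolds has \emph{bounded geometry} if the injectivity radii have a positive lower bound, and if the curvature tensor and each of its covariant derivatives are uniformly bounded. In normal coordinates on balls of a fixed small radius $s_0$, the metrics are then uniformly comparable to the Euclidean one, with uniform bounds on each derivative. We define H\"older norms using these charts.

\begin{lem}[Schauder estimate with an $L^2$-term]\label{lem: Schauder}
For a sequence with bounded geometry there is a constant $C$ such that on each member, every symmetric $(0,2)$-tensor $h\in C^{2,1/2}$ satisfies
\[
 \|h\|_{C^{2,1/2}}\leq C\big(\|\cL h\|_{C^{0,1/2}}+\|h\|_{L^2}\big).
\]
\end{lem}

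\begin{proof}
The principal part of $\cL$ is scalar. So the interior Schauder estimate \cite[Theorem 6.2]{GT01} and interpolation give this inequality with $\|h\|_{C^0}$ in place of $\|h\|_{L^2}$. For $s\leq s_0$, average the inequality $|h|(x)\leq |h|(y)+s\|\nabla h\|_{C^0}$ over all $y$ in the ball of radius $s$ about $x$. This yields
\[
 \|h\|_{C^0}\leq Cs^{-n/2}\|h\|_{L^2}+s\|\nabla h\|_{C^0}.
\]
For a small fixed $s$, the last term is absorbed by $\|h\|_{C^{2,1/2}}$.
\end{proof}

\subsection{Rigidity and equivariant maps}\label{subsec: rigidity}

We scale negatively curved symmetric spaces so that their maximal sectional curvature is $-1$.

\begin{thm}[Mostow \cite{Mos73}]\label{thm: Mostow}
Let $f$ be a homotopy equivalence between closed negatively curved locally symmetric manifolds of dimension at least three. Then each lift of $f$ to the universal covers is at bounded distance from an isometry.
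\end{thm}

This isometry is unique, by the following more general observation.
\begin{enumerate}
\item[(U)] Two distance preserving maps between negatively curved symmetric spaces of dimension at least two coincide if they are at bounded distance.
\end{enumerate}
Indeed, every geodesic line has the same image under both maps, and every point is the intersection of two lines. In particular, for a manifold as in Theorem \ref{thm: Mostow}, each automorphism of the deck group is conjugation by a unique isometry of the universal cover.

We also use Cartan's center of mass in the following well-known way.

\begin{lem}[Equivariant maps]\label{lem: equivariant}
Let a discrete group $\Pi$ act properly, cocompactly and isometrically on Hadamard manifolds $Y_1$ and $Y_2$. Then $Y_1$ and $Y_2$ are $\Pi$-equivariantly homotopy equivalent.
\end{lem}

\begin{proof}
Fix $y_0\in Y_2$ and a compactly supported continuous function $\eta\geq0$ on $Y_1$ which is positive somewhere on every orbit. Send $x\in Y_1$ to the minimum point of the uniformly convex function
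\[
 y\mapsto\sum_{\gamma\in\Pi}\eta(\gamma^{-1}x)\,d(y,\gamma y_0)^2.
\]
This map is continuous and equivariant. The same recipe gives an equivariant map $Y_2\to Y_1$. Both compositions are equivariantly homotopic to the identity along geodesics.
\end{proof}

\section{Almost orthogonal totally geodesic hypersurfaces}\label{sec: hypersurfaces}

From now on $n\geq4$ is fixed. Submanifolds are allowed to be disconnected. The following proposition is the precise form of \eqref{eq: key}.

\begin{prop}[Almost orthogonal hypersurfaces]\label{prop: hypersurfaces}
There is a closed hyperbolic $n$-manifold $M_0$ with a closed totally geodesic submanifold $\Sigma_0$ of codimension two such that the following holds. For each integer $N\geq2$, some finite cover $M_N$ of $M_0$ contains closed embedded two-sided totally geodesic hypersurfaces $H_1,H_2$ with the properties below. Here a \emph{wall of type $i$} is a component of the preimage of $H_i$ in $\bbH^n$.
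\begin{enumerate}[(i)]
\item Distinct walls of the same type have distance greater than $\log N$. Walls of different types either have distance greater than $\log N$ or cross at the angle
\[
 \alpha_N=\arccos\frac{1}{\sqrt{1+N^2}}.
\]
\item $\Sigma_N=H_1\cap H_2$ is not empty, and the covering map sends it injectively into $\Sigma_0$.
\end{enumerate}
\end{prop}

Thus $\Sigma_N$ is isometric to a union of components of $\Sigma_0$. We postpone the proof to the end of the section and first construct our manifolds.

Let $N$ be so large that $R=\frac12\log N\geq2$, and let $r$ be the distance from $\Sigma_N$. By (i), the intersection of two walls has distance greater than $2R$ from every other wall. Hence $\{r<R\}$ is an embedded tube, and the unit normals of $H_1$ and $H_2$ identify it with the product $\Sigma_N\times D_R$ of $\Sigma_N$ and a disk. In polar coordinates its metric is
\[
 dr^2+\sinh^2(r)\,d\theta^2+\cosh^2(r)\,g_{\Sigma_N}.
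\]
The set $H_1\cup H_2$ divides each disk into four sectors, with angles $\alpha_N$ and $\pi-\alpha_N$.

Let $W_N$ be the manifold with corners obtained by cutting $M_N$ along $H_1\cup H_2$. Its boundary is the union of the two \emph{faces} $\partial_1W_N$ and $\partial_2W_N$, which lie over $H_1$ and $H_2$. They intersect in the \emph{corner}, which consists of four copies of $\Sigma_N$. A component $W$ of $W_N$ which meets the corner is called a \emph{piece} of $M_N$.

Let $G=\langle s_1,s_2\rangle=(\bbZ/2\bbZ)^2$. The \emph{double} of a piece $W$ is the closed connected manifold
\[
 X(W)=(G\times W)/\sim,\qquad (\gamma,w)\sim(\gamma s_i,w)\quad\text{for }w\in\partial_iW.
\]
The group $G$ acts on it with quotient $W$. The fixed point set $F_i$ of $s_i$ is the double of the face $\partial_iW$ along its totally geodesic boundary. So $F_i$ is a closed hyperbolic $(n-1)$-manifold, possibly disconnected. The fixed point set of $s_1s_2$ is $B=F_1\cap F_2$, a copy of the corner of $W$.

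The function $r$ pulls back to $X(W)$, and the metric of $W$ defines a smooth hyperbolic metric on $X(W)\setminus B$. Around a component $B_0$ of $B$, four equal sectors form a tube $B_0\times D_R$, which we give the product smooth structure. On this tube $G$ acts by the reflections in the axes of $D_R$, and the metric is
\begin{equation}\label{eq: cone}
 dr^2+c^2\sinh^2(r)\,d\theta^2+\cosh^2(r)\,g_{B_0},\qquad
 c=\frac{2\alpha_N}{\pi}\ \text{ or }\ c=2-\frac{2\alpha_N}{\pi},
\end{equation}
with $\theta\in\bbR/2\pi\bbZ$. Fix a smooth function $\chi:\bbR\to[0,1]$, independent of $N$, with $\chi(r)=0$ for $r\leq\frac12$ and $\chi(r)=1$ for $r\geq1$. Replacing $c$ in \eqref{eq: cone} by $1+(c-1)\chi(r)$ gives a smooth $G$-invariant metric $g_N$ on $X(W)$. Only the coefficient of $d\theta^2$ has changed, so $g_N$ still induces the hyperbolic metric on the totally geodesic hypersurfaces $F_i$.

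Let $E_N$ be the curvature tensor of $g_N$ minus the algebraic curvature tensor of constant curvature $-1$ determined by $g_N$.

\begin{cor}[The almost hyperbolic metric]\label{cor: approx}
The following holds as $N\to\infty$, uniformly over the pieces $W$ of $M_N$.
\begin{enumerate}[(i)]
\item $\|E_N\|_{C^m}\to0$ for every $m$, and $\|E_N\|_{L^2}\to0$.
\item $\vol(X(W),g_N)\to\infty$.
\item The injectivity radius of $g_N$ stays bounded away from zero.
\end{enumerate}
\end{cor}

\begin{proof}
The tensor $E_N$ is supported in $\{\frac12\leq r\leq1\}$. There $g_N$ is given by a fixed formula which is smooth in $c$ and hyperbolic for $c=1$. Thus $\|E_N\|_{C^m}\leq C_m|\alpha_N-\frac\pi2|$. The support has volume at most $C\vol(B)\leq4C\vol(\Sigma_0)$, and (i) follows. Part (ii) holds because $X(W)$ contains a tube $B_0\times D_R$, where $R\to\infty$ and $B_0$ is isometric to one of the finitely many components of $\Sigma_0$.

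For large $N$ the curvature is negative. So for (iii) it suffices to show that a closed geodesic $\sigma$ of length less than $\frac12$ is at least as long as some closed geodesic of $M_0$. If $\sigma$ meets $\{r\leq1\}$, then it lies in a tube $B_0\times D_R$. Its projection to $B_0$ is an essential loop which is no longer than $\sigma$, and $B_0$ is totally geodesic in $M_0$. This settles the first case.

Now let $\sigma\subset\{r>1\}$, and suppose that $\sigma$ crosses $F_1\cup F_2$ transversely. The arc up to its next return to $F_1\cup F_2$ lies in one copy of $W$. It lifts to a segment in $\bbH^n$ of length less than $\frac12$ from a point $p$ of a wall $P$ to a different wall $P'$. By Proposition \ref{prop: hypersurfaces}(i), these walls cross at the angle $\alpha_N$. But then
\[
 \sinh d(p,P')=\sin(\alpha_N)\sinh d(p,P\cap P')\geq\tfrac{2}{\sqrt5}\sinh 1>\sinh\tfrac12,
\]
which is absurd. Hence $\sigma$ lies in one copy of $W$ and projects to a closed geodesic of $M_0$.
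\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: hypersurfaces}]
Equip $\bbR^{n+1}$, with standard basis $e_0,\dots,e_n$, with the form
\[
 \langle x,y\rangle=-\sqrt2\,x_0y_0+x_1y_1+\dots+x_ny_n,
\]
and realize $\bbH^n$ as a sheet of $\{\langle x,x\rangle=-1\}$. A vector $v$ with $|v|^2=\langle v,v\rangle>0$ defines a hyperplane $v^\perp\subset\bbH^n$. If $v^\perp$ and $w^\perp$ have distance at most $d$, then $|\langle v,w\rangle|\leq|v||w|\cosh d$.

Let $\Lambda=\bbZ[\sqrt2]^{n+1}$. Let $\Gamma_0$ be the group of isometries of $\bbH^n$ whose matrices preserve $\Lambda$ and are congruent to the identity modulo $3$. The Galois conjugate of our form is positive definite, so $\Gamma_0$ is a cocompact lattice (\cite{BHC62}; see also \cite[Section 2]{BT11}). It is torsion free by Minkowski's lemma. Put $M_0=\Gamma_0\backslash\bbH^n$. For $0\neq x\in\bbZ e_1+\bbZ e_2$ and a positive integer $k$, define
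\[
 V_k(x)=\{v\in\Lambda\mid\langle v,v\rangle=\langle x,x\rangle,\ v\equiv x\bmod k\Lambda\}.
\]

\smallskip\noindent
\textit{Step 1. Let $v\in V_k(x)$ and $w\in V_k(y)$. Suppose that $v^\perp$ and $w^\perp$ have distance at most $d$, where
\begin{equation}\label{eq: level}
 2(1+\cosh d)\,|x|^2|y|^2<k^2.
\end{equation}
Then $\langle v,w\rangle=\langle x,y\rangle$. If moreover $x=y$, then $v=w$.}

\smallskip
The number $z=\langle v,w\rangle-\langle x,y\rangle$ lies in $k\bbZ[\sqrt2]$, and $|z|\leq(1+\cosh d)|x||y|$. By the Cauchy--Schwarz inequality for the conjugate form, its Galois conjugate satisfies $|\bar z|\leq2|x||y|$. So $z\bar z\in k^2\bbZ$ has absolute value less than $k^2$, and $z=0$. If $x=y$, it follows that $\langle v-w,v-w\rangle=0$. Since the conjugate form is definite, this gives $v=w$.

\smallskip\noindent
\textit{Step 2. Construction of the hypersurfaces.}

\smallskip
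Inequality \eqref{eq: level} holds for $x,y\in\{e_1,e_2\}$, $k=3$ and $d=1$. Hence for $i=1,2$, the $\Gamma_0$-invariant family of hyperplanes $v^\perp$ with $v\in V_3(e_i)$ is $1$-separated, and it projects to a closed embedded hypersurface of $M_0$. These two hypersurfaces meet orthogonally. Let $\Sigma_0$ be their intersection.

For $N\geq2$ put
\[
 a_1=e_1,\qquad a_2=e_1+Ne_2,\qquad k=3N^3,
\]
\[
 \Gamma_N=\{\gamma\in\Gamma_0\mid\gamma a_i\equiv a_i\bmod k\Lambda\ \text{ for }i=1,2\},\qquad M_N=\Gamma_N\backslash\bbH^n.
\]
The group $\Gamma_N$ has finite index in $\Gamma_0$ and preserves $V_k(a_i)$. Let $H_i\subset M_N$ be the image of the union of all $v^\perp$ with $v\in V_k(a_i)$. Since $2(1+N)(2N^2)^2<9N^6$, inequality \eqref{eq: level} holds for $x,y\in\{a_1,a_2\}$ and $d=\log N$. As $\langle a_1,a_2\rangle=|a_1||a_2|\cos\alpha_N$, Step 1 shows that $H_i$ is closed and embedded and that (i) holds. It also shows that $v\in V_k(a_i)$ is determined by $v^\perp$. So these vectors define a nowhere vanishing normal field along $H_i$. Finally, $a_1^\perp$ meets $a_2^\perp$, and therefore $\Sigma_N\neq\emptyset$.

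\smallskip\noindent
\textit{Step 3. The intersection $\Sigma_N$ injects into $\Sigma_0$.}

\smallskip
Let $p\in\bbH^n$ lie over $\Sigma_N$, say $p\in v^\perp\cap w^\perp$ with $v\in V_k(a_1)$ and $w\in V_k(a_2)$. Consider the vector
\[
 u=\frac{w-v}{N}.
\]
Since $w-v\equiv Ne_2\bmod 3N^3\Lambda$, we have $u\in\Lambda$ and $u\equiv e_2\bmod3\Lambda$. By Step 1, the pairs $(v,w)$ and $(a_1,a_2)$ have the same Gram matrix, so $\langle u,u\rangle=1$. Thus $v\in V_3(e_1)$, $u\in V_3(e_2)$ and $p\in v^\perp\cap u^\perp$. This shows that $p$ lies over $\Sigma_0$.

Let $p'$ be a second point over $\Sigma_N$, with corresponding vectors $v',w',u'$, and suppose that $p'=\gamma p$ for some $\gamma\in\Gamma_0$. The hyperplanes of the vectors $\gamma v,v'\in V_3(e_1)$ both contain $p'$, so $\gamma v=v'$ by Step 1. Likewise $\gamma u=u'$, and hence $\gamma w=w'$. Reducing $\gamma v=v'$ and $\gamma w=w'$ modulo $k\Lambda$ gives $\gamma a_i\equiv a_i$ for $i=1,2$. Therefore $\gamma\in\Gamma_N$, and $p,p'$ define the same point of $M_N$.
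\end{proof}

\section{Construction of the Einstein metric}\label{sec: Einstein}

For each large $N$, let $X_N$ be the double of an arbitrary piece of $M_N$. By Corollary \ref{cor: approx}, the sequence $(X_N,g_N)$ has bounded geometry. In this section $\Phi$ and $\cL$ refer to $g_N$, and all constants are independent of $N$. For symmetric $(0,2)$-tensors we use the complete norms
\[
 \|h\|_2=\|h\|_{C^{2,1/2}}+\|h\|_{H^1},\qquad \|f\|_0=\|f\|_{C^{0,1/2}}+\|f\|_{L^2},
\]
where $\|h\|_{H^1}^2=\int|h|^2+|\nabla h|^2$.

\subsection{Inverting the linearization}

\begin{prop}[Uniform invertibility]\label{prop: invertible}
For large $N$ the operator $\cL:C^{2,1/2}\to C^{0,1/2}$ is bijective, and $\|h\|_2\leq C_0\|\cL h\|_0$.
\end{prop}

\begin{proof}
We use Koiso's argument \cite{Koi78}. Inserting the curvature tensor of $g_N$ into $\Delta_L$ gives
\begin{equation}\label{eq: L}
 2\cL h=\nabla^*\nabla h-2h+2(\tr h)g_N+E_N*h.
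\end{equation}
Integrating by parts and commuting two derivatives, we also have
\[
 0\leq\int\frac12\sum_{i,j,l}(\nabla_ih_{jl}-\nabla_jh_{il})^2+|\delta h|^2
 =\int|\nabla h|^2-n|h|^2+(\tr h)^2+E_N*h*h.
\]
For large $N$, these two formulas imply
\[
 2\int\langle\cL h,h\rangle\geq\big(n-2-C\|E_N\|_{C^0}\big)\int|h|^2\geq\int|h|^2.
\]
Moreover, \eqref{eq: L} shows that $\int|\nabla h|^2\leq2\int\langle\cL h,h\rangle+3\int|h|^2$. Hence $\|h\|_{H^1}\leq10\|\cL h\|_{L^2}$, and Lemma \ref{lem: Schauder} gives the asserted estimate. In particular $\cL$ is injective. It is elliptic and formally self-adjoint, so it is surjective by the Fredholm alternative.
\end{proof}

\subsection{Solving the Einstein equation}

\begin{thm}[Pinched Einstein metrics]\label{thm: Einstein}
For large $N$ there is a smooth metric $\hat g_N$ on $X_N$ with $\Ric(\hat g_N)=-(n-1)\hat g_N$. Its sectional curvature tends to $-1$ uniformly as $N\to\infty$.
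\end{thm}

\begin{proof}
For $h,h'$ in a fixed small $\|\cdot\|_2$-ball about $0$, formula \eqref{eq: expansion} implies
\begin{equation}\label{eq: quadratic}
 \|Q(h)-Q(h')\|_0\leq C_1\big(\|h\|_2+\|h'\|_2\big)\|h-h'\|_2.
\end{equation}
For the H\"older part of the norm, this is the usual product estimate. For the $L^2$-part, put $t=h-h'$ and note that pointwise
\[
 |Q(h)-Q(h')|\leq C\Big(|t||\nabla^2h|+|h'||\nabla^2t|+|t||\nabla h|^2+|\nabla t|\big(|\nabla h|+|\nabla h'|\big)\Big).
\]
In each summand, estimate the first factor in $L^2$ and the rest in $C^0$.

The tensor $\Phi(0)=\Ric(g_N)+(n-1)g_N$ is a contraction of $E_N$. So $\rho_N=2C_0\|\Phi(0)\|_0$ tends to zero by Corollary \ref{cor: approx}(i). For large $N$ we have $C_0C_1\rho_N\leq\frac14$. Then by Proposition \ref{prop: invertible} and \eqref{eq: quadratic}, the map
\[
 h\mapsto-\cL^{-1}\big(\Phi(0)+Q(h)\big)
\]
sends the ball $\{\|h\|_2\leq\rho_N\}$ into itself and is $\frac12$-Lipschitz there. Its fixed point $h_N$ satisfies $\Phi(h_N)=0$. Since $\|h_N\|_{C^2}\to0$ and $\|E_N\|_{C^0}\to0$, the sectional curvature of $\hat g_N=g_N+h_N$ tends to $-1$. By Lemma \ref{lem: zeros}, this metric is smooth and Einstein.
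\end{proof}

\section{Doubles not homotopy equivalent to locally symmetric spaces}\label{sec: not symmetric}

In this section $N$ is so large that $g_N$ is negatively curved on the double of every piece of $M_N$. What remains to be shown is the following.

\begin{thm}\label{thm: not symmetric}
For at least one piece $W$ of $M_N$, the double $X(W)$ is not homotopy equivalent to a closed locally symmetric space.
\end{thm}

\subsection{Making the corner right-angled}

The next lemma is where the assumption $n\geq4$ is essential.

\begin{lem}[Right-angled replacement]\label{lem: right angle}
Let $W$ be a piece whose double is homotopy equivalent to a closed locally symmetric space. Then there are
\begin{enumerate}[(i)]
\item a compact hyperbolic manifold with corners $W'$, bounded by two totally geodesic faces $\partial_1W'$ and $\partial_2W'$ which meet at right angles, and
\item a homotopy equivalence $W\to W'$ which restricts to a homeomorphism $\partial W\to\partial W'$ and to isometries $\partial_iW\to\partial_iW'$.
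\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be a closed locally symmetric space homotopy equivalent to $X=X(W)$. Denote the universal covers by $\tilde Z$ and $\tilde X$, and identify both deck groups with one group $\Gamma$. The symmetric space $\tilde Z$ has dimension $n$. It is contractible, so it has no compact factor and is nonpositively curved. It is quasi-isometric to $\tilde X$, so it is Gromov hyperbolic and contains no flat plane. Hence it has rank one and negative curvature. We scale it as in Section \ref{subsec: rigidity}.

\smallskip\noindent
\textit{Step 1. The action of $G$ on $Z$.}
Let $\Pi$ be the group of all lifts of elements of $G$ to $\tilde X$, so that $\Pi/\Gamma=G$. Each element of $\Pi$ acts on $\Gamma$ by conjugation. By Mostow rigidity, this automorphism is induced by a unique isometry of $\tilde Z$. In this way the action of $\Gamma$ on $\tilde Z$ extends to $\Pi$. The extended action is proper and cocompact, because $\Gamma$ has finite index. Lemma \ref{lem: equivariant} provides a $\Pi$-homotopy equivalence $\tilde f:\tilde X\to\tilde Z$, which descends to a $G$-homotopy equivalence $f:X\to Z$.

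\smallskip\noindent
\textit{Step 2. The quotient $W'=Z/G$.}
Equivariant maps and homotopies restrict to fixed point sets. So for every subgroup $K\leqslant G$, the map $f:X^K\to Z^K$ is a homotopy equivalence. The components of these sets are closed manifolds, and hence corresponding components have the same dimension. It follows that $F_i'=Z^{s_i}$ is a nonempty totally geodesic hypersurface and that $B'=F_1'\cap F_2'=Z^G$ has codimension two. Since $X^G=X^{s_1s_2}$, the inclusion $Z^G\subset Z^{s_1s_2}$ is a homotopy equivalence of closed manifolds, and therefore an equality.

In particular, the isotropy group of a point of $\tilde Z$ contains a hyperplane reflection. In rank one, this group is transitive on unit vectors. So it contains all reflections and equals ${\rm O}(n)$, and $Z$ is real hyperbolic. At a point of $B'$, the differentials of $s_1$ and $s_2$ are distinct commuting reflections. Thus $F_1'$ and $F_2'$ are orthogonal. Since $G$ acts freely outside of $F_1'\cup F_2'$, the quotient $W'=Z/G$ with the faces $\partial_iW'=F_i'/G$ is as in (i).

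\smallskip\noindent
\textit{Step 3. The faces.}
The map $f:F_i\to F_i'$ is a homotopy equivalence of closed hyperbolic manifolds of dimension $n-1\geq3$. Each component $P$ of the preimage of $F_i$ in $\tilde X$ is totally geodesic, hence a copy of $\bbH^{n-1}$, and the same is true for $F_i'$. By Theorem \ref{thm: Mostow} and (U), the map $\tilde f|_P$ is at bounded distance from a unique isometry of $P$ onto the hyperplane containing $\tilde f(P)$. By uniqueness, these isometries are jointly $\Pi$-equivariant. So they descend to a $G$-equivariant isometry $\varphi_i:F_i\to F_i'$ homotopic to $f|_{F_i}$. By equivariance, $\varphi_i(B)=B'$.

Each component of the preimage of $B$ in $\tilde X$ is a copy of $\bbH^{n-2}$. On it the lifts of $\varphi_1$ and $\varphi_2$ are both at bounded distance from $\tilde f$, so they agree by (U). Thus $\varphi_1$ and $\varphi_2$ combine to a homeomorphism $\varphi:F_1\cup F_2\to F_1'\cup F_2'$. The geodesic homotopy in $\tilde Z$ shows that $\varphi$ is $G$-homotopic to the restriction of $f$.

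Now divide by $G$. The map $f$ induces a homotopy equivalence $W\to W'$ whose restriction to $\partial W$ is homotopic to the homeomorphism induced by $\varphi$. Extending this homotopy over $W$ gives (ii).
\end{proof}

\subsection{Regluing, and the proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm: not symmetric}]
Suppose that Lemma \ref{lem: right angle} applies to every piece. Replace each piece $W$ by $W'$, and leave the other components of $W_N$ unchanged. We obtain a hyperbolic manifold $W_N'$ with right-angled corners and a homotopy equivalence $W_N\to W_N'$ which identifies the boundaries, isometrically on each face. By \cite[Proposition 0.19]{Hat02}, it is a homotopy equivalence relative to the boundary.

Glue the faces of $W_N'$ by the isometries which recover $M_N$ from $W_N$, and call the result $M'$. Our map descends to a homotopy equivalence $\psi:M_N\to M'$. At a point of $\psi(\Sigma_N)$, four right-angled sectors are glued cyclically, along faces of alternating type. At the other points of $\psi(H_1\cup H_2)$, two half-balls are glued. Therefore $M'$ is a closed hyperbolic manifold, and $\psi(H_1)$ and $\psi(H_2)$ are closed embedded totally geodesic hypersurfaces which meet orthogonally.

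Let $P_1,P_2\subset\bbH^n$ be two crossing walls for $M_N$. A lift $\tilde\psi$ of $\psi$ maps $P_i$ into a hyperplane $P_i'$ lying over $\psi(H_i)$. The hyperplanes $P_1'$ and $P_2'$ intersect, so they are orthogonal. By Theorem \ref{thm: Mostow}, $\tilde\psi$ is at bounded distance from an isometry $I$. The hyperplane $I(P_i)$ lies in a bounded neighborhood of $P_i'$ and hence equals $P_i'$. Thus $P_1$ and $P_2$ are orthogonal, contrary to $\alpha_N\neq\frac\pi2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each large $N$, let $X_N$ be the double provided by Theorem \ref{thm: not symmetric}. It is not homotopy equivalent to a closed locally symmetric space. By Theorem \ref{thm: Einstein}, for large $N$ it carries an Einstein metric whose sectional curvature is negative and lies in $[-1-\epsilon,-1+\epsilon]$.

By Thurston's inequality \cite[Section 0.3]{Gro82}, the volume of a closed $n$-manifold with sectional curvature at most $-\frac12$ is bounded by $C(n)$ times its simplicial volume. So by Corollary \ref{cor: approx}, the simplicial volume of $X_N$ tends to infinity. As it is a homotopy invariant, the manifolds $X_N$ represent infinitely many homotopy types.
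\end{proof}

\end{document}
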